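\documentclass[a4paper,11pt,reqno]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{obs}[theorem]{\!\!}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sG}{\mathsf G}
\newcommand{\tr}{\operatorname{tr}}

\title{A quenched invariance principle for planar diffusions\\ with weak random drift}
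\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation $\mathrm dX_t=b(X_t)\dd t+\mathrm dB_t$ on $\R^2$. The drift $b$ is a small, stationary, isotropic random function or distribution of regularity $>-\frac12$. It has finite range of dependence and admits periodic versions, but it need not be a gradient or divergence free. We prove that for almost every $b$ the diffusively rescaled process converges to a nondegenerate Brownian motion. This is the analogue, in the critical dimension two, of the theorems of Bricmont--Kupiainen and Sznitman--Zeitouni for $d\ge3$. It confirms a prediction of Derrida--Luck and Fisher.

\bigskip
\emph{Keywords and phrases.} diffusion in random environment, singular diffusion, invariance principle, renormalization, critical dimension.

\emph{MSC 2020.} \emph{Primary.} 60K37, 60F17. \emph{Secondary.} 60H10, 35B27.
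\end{abstract}

\section{Introduction and main results}

This paper is about the long-time behavior of the planar diffusion
\begin{equation}\label{sde}
\mathrm dX_t=b(X_t)\dd t+\mathrm dB_t ,
\end{equation}
where $B$ is a Brownian motion and $b$ is an independent random function or distribution. For drifts of regularity $>-\frac12$, Perkowski and van Zuijlen \cite{PvZ} bound the transition kernel $\Gamma_t$ from above and below by Gaussian kernels, up to a factor $e^{Ct}$. A constant drift shows that this factor is unavoidable if only the norm of $b$ is known. In a centered random medium one may hope that cancellations make $X$ Gaussian again at large times.

Whether they do depends on the dimension $d$. The average of $b$ over a ball of radius $L$ is of order $L^{-d/2}$. During a time $L^2$ it moves the particle by $L^{2-d/2}$, while the noise moves it by $L$. So weak disorder should dominate for $d=1$ and be irrelevant for $d\ge3$, and both statements are theorems. For $d=2$ the two effects have the same order at every scale. We treat this case.

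We write $\PP,\E$ for the law of $b$, and $P_x,E_x$ for the law of $X$ started at $x$ when $b$ is fixed. Our assumptions are as follows.
\begin{itemize}
\item[(A1)] $\|b\|_{B^{-\alpha}_{\infty,1}}\le\varepsilon$ almost surely.
\item[(A2)] The law of the vector field $b$ is invariant under translations and rotations.
\item[(A3)] The restrictions of $b$ to sets at distance greater than $1$ are independent.
\item[(A4)] For every $L\ge100$ there is a stationary random vector field $b^L$ on the torus $\R^2/L\Z^2$ which satisfies (A3) there, whose law is invariant under the rotation by $\pi$, and which has the same law as $b$ on $B(0,L/3)$.
\end{itemize}

\begin{theorem}\label{main}
Let $\alpha\in(0,\frac12)$. There is an $\varepsilon>0$ such that under \textup{(A1)--(A4)} there exists a deterministic $\nu\in(0,\infty)$ with the following property. For $\PP$-almost every $b$ and every $x\in\R^2$, the process $(L^{-1}X_{L^2t})_{t\ge0}$ under $P_x$ converges in law, as $L\to\infty$, to a Brownian motion with covariance $\nu I$.
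\end{theorem}

In particular, the exponential factor in the heat-kernel and escape estimates of \cite{PvZ} disappears on the diffusive scale. Let $p(t,x)=(2\pi t)^{-1}e^{-|x|^2/2t}$.

\begin{corollary}\label{cor}
In the setting of Theorem~\ref{main}, almost surely and for every $x$, the measures $t\,\Gamma_t(x,\sqrt t\,y)\dd y$ converge weakly to $p(\nu,y)\dd y$ as $t\to\infty$. Moreover, for all $r>0$,
\[
\limsup_{t\to\infty}P_x\Big(\sup_{t'\le t}|X_{t'}-x|\ge r\sqrt t\Big)\le4e^{-r^2/(4\nu)} .
\]
\end{corollary}

\begin{remark}
Assumption (A4) holds whenever $b$ is a local, equivariant function of a white noise or a Poisson process: periodize the noise. One example is $b=c\,F/(1+|F|)$, where $c$ is small and $F$ is a vector white noise convolved with a radial test function supported in $B(0,\frac14)$. A distributional example is obtained by putting independently rotated copies of a small, compactly supported element of $B^{-\alpha}_{\infty,1}$ at the points of a Mat\'ern hard-core process of short range.
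\end{remark}

\begin{remark}
The proof shows that the effective disorder at scale $L$ is $O((\log L)^{-1/2})$, see Theorem~\ref{decay}. We make no claim about large disorder, recurrence, or pointwise bounds on $\Gamma_t$ at large times.
\end{remark}

\subsection{Literature}

For $d=1$ the motion is subdiffusive, by the work of Sinai \cite{Si} and Brox \cite{Br}. For $d\ge3$ and weak isotropic disorder, Bricmont and Kupiainen \cite{BK} proved diffusive behavior for random walks, and Sznitman and Zeitouni \cite{SZ} proved a quenched invariance principle for diffusions. Bolthausen and Zeitouni \cite{BZ} analyzed exit laws, also for $d\ge3$. For $d=2$, formal expansions of Derrida and Luck \cite{DL} and Fisher \cite{Fi} predict that the disorder decays logarithmically and that the motion is diffusive. To our knowledge this has remained open, even for smooth drifts; see the survey \cite{Ze}.

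The planar results known to us use a structure that gives access to an invariant measure, as for reversible, divergence-free or balanced media \cite{KLO,La}. This includes two critical models with long-range correlations, in which the motion is not diffusive: the curl of the Gaussian free field \cite{CHT,ABK1}, and its gradient \cite{BDG,ABK2}. Diffusions with distributional drift were constructed in \cite{FIR,CC}, and their heat kernels were estimated on bounded time intervals in \cite{ZZ,PvZ,MP}.

Our proof borrows several ideas. Comparing kernels in H\"older operator norms is due to \cite{SZ}. Using spatial stopping, and showing that one bad region does little harm, is in the spirit of \cite{BZ}. The second-order coefficient in Section~\ref{sec:decay} is the one found in \cite{DL,Fi}, and \cite{DL} also works with periodic samples. Defining a running coupling through a finite-volume observable is familiar from lattice field theory \cite{LWW}.

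The argument has three parts. In Sections~\ref{sec:kernels} and~\ref{sec:step} we coarse-grain with stopping rules that never stop near a bad region. Traps then do not affect the kernels, and a single moment of the error contracts up to one marginal quantity $g$. In Section~\ref{sec:decay} we compare the values of $g$ at different scales through a quantity on the torus that is exactly invariant under coarse-graining, and find that $g$ decreases. In Section~\ref{sec:clock} we put the physical time back.

\subsection{Notation and conventions}

Balls $B(x,r)$ are closed, and $\|\cdot\|_p$ is the norm of $L^p(\PP)$. We fix $\gamma=\frac15$. We write $\|f\|_{\gamma,x}$ for the $C^\gamma$ norm of $f$ on $B(x,1)$, and $\|f\|_\gamma=\sup_x\|f\|_{\gamma,x}$. For a signed kernel $\beta$ with $\beta(x,\cdot)$ supported in $B(x,1)$ we put
\[
\|\beta\|_x=\sup\{\|\beta f\|_{\gamma,x}:\|f\|_\gamma\le1\}.
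\]
Only the values of $f$ on $B(x,2)$ matter here, and if $\beta1=0$ we may subtract a constant from $f$.

The scale ratio $\ell$ is a large power of two, and
\[
R=(\log\ell)^2,\qquad \bar H=\exp\big(\sqrt{\log\ell}\,\big).
\]
Constants $c,C$ depend at most on $\alpha$ unless stated otherwise, and $C_\ell$ may also depend on $\ell$. We write $A\lesssim A'$ for $A\le\bar H^CA'$, so that $\lesssim$ hides a factor $\ell^{o(1)}$. A quantity is \emph{negligible} if it is at most $\ell^Ce^{-cR}$, and hence smaller than any power of $\ell^{-1}$. We first choose $\ell$ large and then $\varepsilon$ small.

Let $\vartheta$ be smooth and radial with $1_{B(0,1)}\le\vartheta\le1_{B(0,2)}$, and let $S_r$ be the Fourier multiplier $\vartheta(rk)$. We index Littlewood--Paley blocks by length:
\[
\Delta_0=I-S_1,\qquad \Delta_r=S_r-S_{2r}\quad(r=1,2,4,\dots,\ell/2),\qquad \Delta_\ell=S_\ell .
\]

For centered variables $(F_z)_{z\in\Z^2}$ with bounded range of dependence, a joint cumulant vanishes unless its indices form a \emph{cluster}, that is, a set of bounded diameter. Suppose that $p$ is even and $\|F_z\|_p\le1$. The $j$-th cumulant of $F=\sum w_zF_z$ is then at most $C\sum|w_z|^j$ for $j\le p$. Hence
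\begin{equation}\label{cum}
\|F\|_p\le C\|F\|_2+C\Big(\sum|w_z|^3\Big)^{1/3}\le C\Big(\sum w_z^2\Big)^{1/2}.
\end{equation}

\section{The diffusion and its coarse-grained kernels}\label{sec:kernels}

\textbf{From now on we assume (A1)--(A4) with $\varepsilon\le1$.}

\begin{obs}\label{facts}
The martingale problem for \eqref{sde} has a unique solution. It is strong Markov and depends weakly continuously on $b$, see \cite[Theorem 1.2]{CC} and \cite[Theorem 2.2]{PvZ}. By \cite[Theorem 1.1]{PvZ}, for $t\le1$,
\[
C^{-1}p(ct,x-y)\le\Gamma_t(x,y)\le Cp(2t,x-y),\qquad|\nabla_x\Gamma_t(x,y)|\le Ct^{-1/2}p(2t,x-y).
\]
So the mean exit time from a ball is bounded in terms of its radius, and $P_x(\sup_{t'\le t}|X_{t'}-x|\ge\frac14)\le Ct$. By mollification, the law of $X$ up to the exit from a ball depends only on $b$ in a neighborhood of that ball, and it is covariant under rigid motions.
\end{obs}

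For each $n\ge0$ we will define a randomized stopping rule for $X$, called a \emph{step of level $n$}. At level $n$ lengths are measured in units of $L_n=\ell^n$, while time is not rescaled. A step started at $x$ stays in $B(x,1)$, depends only on $b$ in $B(x,1)$, and is covariant under rigid motions. Let $K(x,\cdot)$ be the law of its endpoint and $\tau(x)$ its mean duration. Repeating steps gives a Markov chain $(Z_j)$ with kernel $K$. We usually omit the index $n$, and we mark quantities of level $n+1$ by a prime.

\begin{definition}
Let $\bar K=\E K$ and $\beta=K-\bar K$. Thus $\bar K$ is convolution with a radial probability measure on $B(0,1)$; let $DI$ be its covariance. Put
\begin{gather*}
H(x)=\sup_{\|f\|_\infty\le1}\|Kf\|_{\gamma,x},\qquad \xi(x)=\|\beta\|_x+(H(x)-\bar H)_+,\qquad\delta=\Big\|\sup_{B(0,1)}\xi\Big\|_{100},\\
d(x)=\int(y-x)\,\beta(x,\mathrm dy),\qquad a(x)=\int(y-x)^{\otimes2}\beta(x,\mathrm dy).
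\end{gather*}
By isotropy, $\int\E[d(0)\otimes d(y)]\dd y=\sigma I$ for some $\sigma\in[0,C\delta^2]$. The \emph{coupling constant} is $g=2\sigma/D^2$.

Let $\kappa$ be the supremum of $|\E\,\mathsf m(\beta,\beta,\beta)|$ over all trilinear forms $\mathsf m$ satisfying $|\mathsf m(\beta_1,\beta_2,\beta_3)|\le\prod_i\|\beta_i\|_{x_i}$ for some points $x_1,x_2,x_3$. Note that $\kappa\le\delta^3$. Finally, put
\[
T=\E\tau(0),\qquad\tilde\tau=\tau/T-1,\qquad\zeta=\big\|\,\|\tilde\tau\|_{\gamma,0}\big\|_8 .
\]
The level is \emph{admissible} if $\frac12\le DR^2\le2$ and $\delta\le1$. In that case $\|\bar Kf\|_\gamma\le2\bar H\|f\|_\infty$.
\end{definition}

Fix a smooth radial probability density $\rho$ supported in the interior of $B(0,\frac1{20})$. A step of level $0$ from $x$ draws a center $o$ with density $\rho(\cdot-x)$. It ends at an independent exponential time of mean $R^{-2}$, or on leaving $B(o,\frac12)$ if that happens first.

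\begin{lemma}\label{initial}
Let $\ell$ be large. As $\varepsilon\to0$, the quantities $\sup\xi_0$ and $\|\tilde\tau_0\|_\gamma$ tend to zero uniformly in $b$. For small $\varepsilon$, level $0$ is admissible and $\tau_0\ge R^{-2}/2$.
\end{lemma}

\begin{proof}
Fix $o$, let $|f|\le1$, and let $u(x)$ be the mean of $f$ at the end of the step. On $B(o,\frac1{20})$ the Markov property and \ref{facts} give $|u(x)-E_xu(X_t)|\le CR^2t$. Therefore $|u(x)-u(y)|\le C|x-y|t^{-1/2}+CR^2t$. Taking $t=|x-y|^{2/3}$ shows that $K$ maps $L^\infty$ to $C^{2/3}$ with norm at most $CR^2\le\bar H$. The same argument bounds $\tau$ in $C^{2/3}$.

By weak continuity in $b$, the functions $Kf$ and $\tau$ converge uniformly to their Brownian counterparts as $\varepsilon\to0$, uniformly over $\|f\|_\gamma\le1$. Interpolation with the $C^{2/3}$ bounds gives convergence in $C^\gamma$. For Brownian motion, $D=\tau=R^{-2}(1+o(1))$ as $\ell\to\infty$.
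\end{proof}

\begin{definition}[The next level]
Suppose that level $n$ is admissible, and use its units. Put $\lambda=DR^2\ell^{-2}$. Call a point \emph{bad} if $\xi>R^{-4}$ there. Let $\phi(y)=0$ if there is a bad point in $B(y,70)$, and $\phi(y)=1$ otherwise. Let $\chi$ be radial and $1$-Lipschitz with $1_{B(0,\ell/2)}\le\chi\le1_{B(0,\ell/2+1)}$.

A step of level $n+1$ from $x$ draws a center $o$ with density $\ell^{-2}\rho((\cdot-x)/\ell)$, and runs the chain $Z$ from $x$. At each time $j\ge1$ the chain continues with probability $s(Z_j)$ and stops with probability $q(Z_j)$, where
\[
s=(1-\lambda\phi)\,\chi(\cdot-o),\qquad q=1-s .
\]
After stopping, it makes one final step of level $n$.
\end{definition}

The new step has the required locality and covariance. Every step begins with a step of level $0$. So by Lemma~\ref{initial} and \ref{facts}, the chain leaves any bounded set after a number of steps with finite mean. Put $G=\sum_{j\ge0}(sK)^j$, $P=KGq$ and $\cK=PK$, all of which depend on $o$. Then
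\begin{equation}\label{next}
K'=\operatorname{avg}_o\cK,\qquad\cT:=\operatorname{avg}_o(I+KG),\qquad K'-I=\cT(K-I),\qquad\tau'=\cT\tau,
\end{equation}
where $\operatorname{avg}_o$ denotes integration against the law of $o$. A superscript $\circ$ marks the corresponding objects for $K=\bar K$ and $\phi\equiv1$. In particular $K^\circ=\operatorname{avg}_o\cK^\circ$ is a radial convolution.

At each level, $K$ maps $L^\infty$ to $C^{2/3}$ with a deterministic bound. Locally it therefore takes values in a compact set of operators on $C^\gamma$, and all expectations of kernels are Bochner integrals.

The main estimate of the paper is the following. It is proved at the end of Section~\ref{sec:decay}.

\begin{theorem}\label{decay}
If $\ell$ is large and $\varepsilon$ is small, then all levels are admissible and $\delta_n\le C_\ell\,n^{-1/2}$. Moreover, $\sup_n\delta_n\to0$ as $\varepsilon\to0$.
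\end{theorem}

\section{One renormalization step}\label{sec:step}

\textbf{In this section level $n$ is admissible and we use its units.} Until Proposition~\ref{step} we fix the center $o=0$.

Let $\|f\|'=\|f(\ell\,\cdot)\|_\gamma$, and let $|f|_*$ be the $C^\gamma$ norm of $f(\ell\,\cdot)$ on $B(0,\frac1{20})$. Then
\[
|f|_*\le C\ell^\gamma\sup_{|y|\le\ell/20}\|f\|_{\gamma,y}.
\]
For an operator $A$ put $\|A\|_*=\sup\{|Af|_*:\|f\|'\le1\}$, and let $\cH=\sup\{|\cK f|_*:\|f\|_\infty\le1\}$. Given a point $z$, we write
\[
\xi_1=\sup_{B(0,\ell)}\xi,\qquad\xi_2=\sup_{B(0,\ell)\setminus B(z,30)}\xi .
\]

\begin{obs}[Barriers]
Since $\bar K$ is radial, $\bar Kf(y)-f(y)\ge\frac D2\inf_{B(y,1)}\Delta f$. The function
\[
h(y)=(1+|y-z|^2)^{1/(2\log\ell)}
\]
is at most $C$ on $B(z,200\ell)$ and satisfies $\Delta h\ge R^{-1}(1+|y-z|^2)^{-1}$. Hence
\begin{equation}\label{barrier}
Kh(y)-h(y)\ge cR^{-3}(1+|y-z|^2)^{-1}
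\end{equation}
at every $y\in B(z,200\ell)$ with $\xi(y)\le\ell^{-4}$, and at every $y\in B(z,30)$ with $\xi(y)\le R^{-4}$.

Next let $f(y)=e^{\pm Ry_i/(2\ell)}$, $i=1,2$. Then $\bar Kf\le(1+\lambda/4)f$, so $(1-\lambda)Kf\le f$ wherever $\xi\le\ell^{-4}$. Consequently:
\begin{equation}\label{travel}
\parbox{0.85\textwidth}{the probability that the chain, before stopping, travels a distance $\ell/100$ through points with $\xi\le\ell^{-4}$ and $\phi=1$ is negligible.}
\end{equation}
Both statements also hold for $\bar K$.
\end{obs}

\begin{obs}[The unperturbed solution]
For $|\varphi|\le1$ let
\[
u^\circ=G^\circ q^\circ\varphi,\qquad U=\lambda\cR\varphi,\qquad\text{where }\cR=(I-(1-\lambda)\bar K)^{-1}.
\]
By \eqref{travel}, $u^\circ-U$ is negligible on $B(0,2\ell/5)$. By Lemma~\ref{mult}, $|\nabla S_1U|\le R^C/\ell$ and $|\Delta_0U|\lesssim\ell^{-2}$. Since $P^\circ\varphi=\bar Ku^\circ$, this gives
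\begin{equation}\label{ref1}
|P^\circ\varphi|_*\le R^C,\qquad\operatorname{osc}_{B(y,40)}u^\circ\lesssim\ell^{-1}\quad\text{for }|y|\le\ell/3 .
\end{equation}
The equation $u^\circ=q^\circ\varphi+s^\circ\bar Ku^\circ$ then yields
\begin{equation}\label{ref2}
\|u^\circ\|_{\gamma,y}\lesssim1+\|\varphi\|_{\gamma,y},\qquad\|u^\circ-u^\circ(y)\|_{\gamma,y}\lesssim\ell^{-1}(1+\|\varphi\|_{\gamma,y}),
\end{equation}
the first bound for all $y$ and the second for $|y|\le\ell/3$.

The linearizations of $P$ and $\cK$ at $\beta=0$ are
\[
(\cL_P\beta)\varphi=\beta u^\circ+\bar Ku^{(1)},\quad u^{(1)}=G^\circ s^\circ\beta u^\circ,\qquad\cL\beta=(\cL_P\beta)\bar K+P^\circ\beta .
\]
\end{obs}

The next lemma says that one defect is contracted, however large it is.

\begin{lemma}\label{defect}
For every $z$ the following hold.
\begin{enumerate}
\item[(a)] $\|\cL\beta\|_*\lesssim\ell^{\gamma-1}\xi_1+\ell^3\xi_2$. This remains true for any kernel $\beta$ of range one with $\beta1=0$, if $\xi(y)$ is replaced by $\|\beta\|_y$.
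\item[(b)] $\|\cK-\cK^\circ-\cL\beta\|_*+(\cH-\bar H^{1/2})_+\lesssim\ell^{\gamma-1}\xi_1+\ell^C\xi_1\xi_2$.
\item[(c)] $\|\cK-\cK^\circ-\cL\beta\|_*\le C_\ell\xi_1^2$.
\item[(d)] If $\xi_2\le\ell^{-4}$, then $|\cK f-\cK^\circ f|\lesssim\ell^{\gamma-1}\|f\|'$ on $B(0,\ell/20)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $|z|\le2\ell$. Call $z$ \emph{central} if $|z|\le\ell/4$, and put $\eta=\ell^{-1}\xi_1+\ell^2\xi_2$. Only the values of $\varphi$ on $B(0,2\ell/3)$ enter $P\varphi$, and its norms are taken there. We use
\begin{equation}\label{split}
\cK-\cK^\circ=(P-P^\circ)K+P^\circ\beta .
\end{equation}

\noindent$\bullet$ \emph{The linear term.}
Suppose $|F|\le A_1$ on $B(z,30)$ and $|F|\le A_2$ elsewhere. Optional stopping with \eqref{barrier} gives
\begin{equation}\label{green}
|G^\circ s^\circ F|\lesssim A_1+\ell^2A_2 .
\end{equation}
If $z$ is not central, then by \eqref{travel} the term $A_1$ carries a negligible factor on $B(0,\ell/10)$.

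Let $\|\varphi\|_\gamma\le1$. We apply \eqref{green} to $F=\beta u^\circ$, using \eqref{ref2}, and then use $u^{(1)}=s^\circ\beta u^\circ+s^\circ\bar Ku^{(1)}$. This gives $\|u^{(1)}\|_\gamma\lesssim\xi_1+\ell^2\xi_2$ in all cases. It also gives $\|u^{(1)}\|_{\gamma,y}\lesssim\eta$, for all $y$ if $z$ is central and for $|y|\le\ell/11$ otherwise. Thus $|(\cL_P\beta)\varphi|_*\lesssim\ell^\gamma\eta$.

Since $q^\circ=\lambda$ on $B(0,\ell/2)$, the same bounds give, for $\|f\|'\le1$,
\begin{equation}\label{last}
|P^\circ\beta f|_*\lesssim\ell^{\gamma-2}\sup_{B(0,\ell)}|\beta f|+\ell^\gamma\xi_2 .
\end{equation}
This proves (a).

\noindent$\bullet$ \emph{A small defect: $\xi_2\le\ell^{-4}$ and $\xi_1\le R^{-4}$.}
Now $s=s^\circ$, and \eqref{green} and the sentence after it hold for $G$ as well. For $u=Gq\varphi$ the resolvent identity gives $u=u^\circ+u^{(1)}+u^{(2)}$ with $u^{(2)}=Gs\beta u^{(1)}$. Hence
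\[
(P-P^\circ-\cL_P\beta)\varphi=\beta u^{(1)}+Ku^{(2)} .
\]
By \eqref{green}, $|u^{(2)}|\lesssim\eta(\xi_1+\ell^2\xi_2)$ on $B(0,\ell/10)$, whether or not $z$ is central. So the last display has $|\cdot|_*$-norm $\lesssim\ell^\gamma\eta(\xi_1+\ell^2\xi_2)$. In particular $|(P-P^\circ)\varphi|_*\lesssim\ell^\gamma\eta\|\varphi\|_\gamma$. By \eqref{split},
\[
\cK-\cK^\circ-\cL\beta=(P-P^\circ-\cL_P\beta)\bar K+(P-P^\circ)\beta,
\]
and therefore
\begin{equation}\label{small}
\|\cK-\cK^\circ-\cL\beta\|_*\lesssim\ell^\gamma\eta(\xi_1+\ell^2\xi_2).
\end{equation}
If $|f|\le1$, then $\|Kf\|_\gamma\lesssim1$, so \eqref{ref1} gives $\cH\le R^C+1\le\bar H^{1/2}$. This proves (b) and (d) in this case.

\noindent$\bullet$ \emph{A large defect: $\xi_2\le\ell^{-4}$ and $\xi_1>R^{-4}$.}
There is a bad point in $B(z,30)$. So $\phi=0$ on $B(z,40)$, and $\phi=1$ on $B(0,2\ell/3)\setminus B(z,100)$. Let $\varphi=Kf$ with $|f|\le1$, and let $u=Gq\varphi$. We claim that
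\begin{equation}\label{claim}
|u-u^\circ|\lesssim\ell^{-1}\quad\text{on }B(0,\ell/10).
\end{equation}
Follow $u^\circ$ along the chain, and replace it by $\varphi$ at the stopping point. The mean total increment is $u-u^\circ$. The mean increment at a point $y$ is
\[
(q-q^\circ)(\varphi-\bar Ku^\circ)(y)+s\beta u^\circ(y).
\]
For $y\notin B(z,31)$ we have $\|\varphi\|_{\gamma,y}\lesssim1$, so by \eqref{ref2} this increment is $\lesssim\ell^{-2}1_{B(z,100)}(y)+\ell^{-4}s(y)$. If $z$ is not central, we stop on leaving $B(0,\ell/5)$, and \eqref{claim} follows from \eqref{travel}.

Let $z$ be central. An \emph{excursion} runs from a visit to $B(z,31)$ to the next visit outside $B(z,33)$. The chain cannot stop during an excursion. Over an excursion, $u^\circ$ changes by $\lesssim\ell^{-1}$, by \eqref{ref1}, and $h$ increases by at least $c/\log\ell$. All other steps obey \eqref{barrier}. Since $h$ is bounded, the mean number of excursions is $\lesssim1$. Likewise, the mean number of other steps is $\lesssim1$ from $B(z,100)$ and $\lesssim\ell^2$ in total. This proves \eqref{claim}.

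Now $(P-P^\circ)\varphi=K(u-u^\circ)+\beta u^\circ$. By \eqref{claim} and \eqref{ref1}, this is $\lesssim\ell^{-1}$ on $B(0,\ell/20)$. Since $H\le\bar H+\xi_1$, its $|\cdot|_*$-norm is $\lesssim\ell^{\gamma-1}(1+\xi_1)$. Combine this with \eqref{split}, \eqref{ref1}, (a), and \eqref{last}, where $|\beta f|\le2$. As $1\lesssim\xi_1$, we obtain (b) and (d).

\noindent$\bullet$ \emph{The remaining case.}
We always have $\cH\lesssim\ell^\gamma(1+\xi_1)$, because $\cK f$ is $K$ applied to a function bounded by $\|f\|_\infty$. With (a) this gives (b) if $\xi_2>\ell^{-4}$, and (c) if $\xi_1>\ell^{-4}$. If $\xi_1\le\ell^{-4}$, then (c) follows from \eqref{small}.
\end{proof}

We now use independence to show that $g$ is the only marginal part of the linear term.

\begin{lemma}\label{linear}
$\big\|\,\|\cL\beta\|_*\big\|_{100}\le C_\ell\sqrt g+\ell^{-1/6}\delta$.
\end{lemma}

\begin{proof}
We have $\|\xi_1\|_{100}\le C\ell^{1/50}\delta$ and $\frac1{50}-\gamma<-\frac16$. So terms of size $\lesssim\ell^{-\gamma}\xi_1$ are harmless. Let $\|f\|'\le1$. Then $|\beta f|\le C\ell^{-\gamma}\xi_1$ on $B(0,\ell)$, so $P^\circ\beta f$ is harmless by \eqref{ref1}.

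Let $\varphi=\bar Kf$. Let $\chi_1$ be a smooth cutoff at scale $\ell$, equal to $1$ on $B(0,\ell/4)$ and supported in $B(0,\ell/3)$. By \eqref{travel}, $(\cL_P\beta)\varphi$ agrees with $\cR F$, where $F=\chi_1\beta U$, up to a negligible multiple of $\xi_1$ in $|\cdot|_*$. Write $U_r=\Delta_rU$. Lemma~\ref{mult} gives, for $r\ge1$, $i\le3$ and any function $F_1$,
\begin{gather}
\|\nabla^iU_r\|_\infty\lesssim\ell^{-2-\gamma}r^{2+\gamma-i},\qquad\|U_0\|_\gamma\lesssim\ell^{-2-\gamma},\notag\\
\|\cR\Delta_rF_1\|'\lesssim(\ell/r)^\gamma r^2\|F_1\|_\infty,\qquad\|\cR\Delta_0F_1\|'\lesssim\ell^\gamma\|F_1\|_\gamma .\label{schauder}
\end{gather}
Since $\|F\|_\gamma\lesssim\ell^{-1}\xi_1$, the term $\cR\Delta_0F$ is harmless. By Taylor's formula,
\[
F=\sum_{r\ge1}\chi_1\big(d\cdot\nabla U_r+\tfrac12a:\nabla^2U_r\big)+F_{\rm rem},\qquad|F_{\rm rem}|\lesssim\ell^{-2-\gamma}\xi_1,
\]
and $\sum_{r\ge1}\cR\Delta_rF_{\rm rem}$ is harmless.

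When $\Delta_{r'}$ acts on the $r$-th summand, we may replace $\chi_1d$ and $\chi_1a$ by their images under $S_{r_0}$, where $r_0=\min(r,r')/8$. What remains is therefore
\begin{equation}\label{double}
\lesssim\ell^{-2}\sum_{r,r'\ge1}(r')^{2-\gamma}\Big(r^{1+\gamma}\|S_{r_0}(\chi_1d)\|_\infty+r^\gamma\|S_{r_0}(\chi_1a)\|_\infty\Big),
\end{equation}
which no longer depends on $f$.

The Fourier transform of the covariance of $d$ is $\sigma I+O(\delta^2|k|)$. So $S_{r_0}(\chi_1d)(x)$ has standard deviation at most $C(\sqrt\sigma\,r_0^{-1}+\delta r_0^{-3/2})$. By \eqref{cum}, its $L^{100}(\PP)$ norm is at most $C(\sqrt\sigma\,r_0^{-1}+\delta r_0^{-4/3})$. These bounds decay rapidly in $|x|/\ell$. Bernstein's inequality bounds the supremum in $x$ by the $L^{100}(\mathrm dx)$ norm, and we obtain
\begin{equation}\label{lowpass}
\begin{aligned}
\big\|\,\|S_{r_0}(\chi_1d)\|_\infty\big\|_{100}&\le C\ell^{1/50}\big(\sqrt\sigma\,r_0^{-1}+\delta r_0^{-1-\gamma}\big),\\
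\big\|\,\|S_{r_0}(\chi_1a)\|_\infty\big\|_{100}&\le C\ell^{1/50}\delta r_0^{-1}.
\end{aligned}
\end{equation}
For $r,r'\le\ell$, both $(r')^{2-\gamma}r^{1+\gamma}r_0^{-1-\gamma}$ and $(r')^{2-\gamma}r^\gamma r_0^{-1}$ are at most $C\ell^{2-\gamma}$. So the terms with $\delta$ contribute $\lesssim\ell^{1/50-\gamma}\delta$ to \eqref{double}. The others contribute at most $C_\ell\sqrt g$.
\end{proof}

\begin{proposition}\label{step}
If $\ell$ is large and $\delta$ is small depending on $\ell$, then level $n+1$ is admissible and
\[
\delta'\le\tfrac12\delta+C_\ell\sqrt g,\qquad\kappa'\le\tfrac12\kappa+C_\ell\delta^4 .
\]
\end{proposition}

\begin{proof}
Write $\bar\cL=\operatorname{avg}_o\cL$. Since $\E\beta=0$, Lemma~\ref{defect}(c) shows that $\bar K'-K^\circ$ has norm at most $C_\ell\delta^2$. It also shows that
\begin{equation}\label{betaprime}
\beta'=\bar\cL\beta+\mathcal Q,
\end{equation}
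where the local norms of $\mathcal Q$ are at most $C_\ell\delta^2$ in $L^{50}(\PP)$. In the new units $K^\circ$ has variance $D\ell^{-2}\cT^\circ1=R^{-2}(1+o(1))$, because $\cT^\circ1=1+\lambda^{-1}$ up to a negligible error. Hence $\frac12\le D'R^2\le2$.

For each center $o$, apply Lemma~\ref{defect}(b) with a point $z\in B(o,\ell)$ such that $\xi(z)\ge\xi_1/2$. Then $\xi_1\xi_2\le2\sup\xi(y)\xi(y')$, where the supremum is over $y,y'\in B(o,\ell)$ with $|y-y'|>30$. By independence, $\|\xi_1\xi_2\|_{100}\le C_\ell\delta^2$. Averaging over $o$ against the smooth weight costs only a constant in the H\"older norms, and $C\bar H^{1/2}\le\bar H$. With Lemma~\ref{linear} we get
\[
\delta'\le C_\ell\sqrt g+C\ell^{-1/6}\delta+C_\ell\delta^2 .
\]

For $\kappa'$, the terms containing $\mathcal Q$ contribute at most $C_\ell\delta^4$. Let $(\psi_z)_{z\in\Z^2}$ be a smooth partition of unity with $\psi_z$ supported in $B(z,\frac34)$. By Lemma~\ref{defect}(a), the local norms of $\bar\cL(\psi_z\beta)$ are $\lesssim\ell^{\gamma-1}\|\beta\|_z$. When we expand $\E\,\mathsf m(\bar\cL\beta,\bar\cL\beta,\bar\cL\beta)$, only clusters of three indices contribute, and there are at most $C\ell^2$ of them. Their total is $\lesssim\ell^{2+3(\gamma-1)}\kappa=\ell^{-2/5}\kappa$.
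\end{proof}

\section{Decay of the disorder}\label{sec:decay}

\textbf{In this section $\ell$ is fixed and all constants may depend on it.} Level $n$ is admissible.

Let $\Lambda\ge100$ be an integer. By locality, $K$ and $\tau$ are also defined for the periodic drift $b^{\Lambda L_n}$. They then live on the torus of side $\Lambda$, whose average we denote by $\langle\cdot\rangle$. We keep the kernel $\bar K$ of the plane. By (A4), $\beta$ is centered and has the same cumulants up to order four as in the plane. Put $\xi_*=\sup\xi$.

\begin{obs}\label{floquet}
For small $\theta\in\mathbb C^2$ let $K_\theta=e^{-\theta\cdot x}Ke^{\theta\cdot x}$, acting on periodic $C^\gamma$ functions, and define $\bar K_\theta$ and $\beta_\theta$ likewise. Let $\sG_\theta$ be the inverse of $\bar K_\theta1-\bar K_\theta$ on functions of mean zero, extended by zero on constants, and write $\sG=\sG_0$. The symbol of $\sG$ is $\hat\sG(k)=(1-\hat{\bar K}(k))^{-1}$ for $k\ne0$, and it equals $2/(D|k|^2)+O(1)$.

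We split convolution operators into a \emph{low} and a \emph{high} part by means of $\vartheta$ and $1-\vartheta$. By Lemma~\ref{mult}, the high parts of $\sG$, $\sG^2$ and $\nabla_\theta\sG_\theta|_{\theta=0}$ are periodizations of measures that do not depend on $\Lambda$ and have tails $O(|x|^{-10})$. In particular, $\sG$ has norm at most $\Lambda^C$.

Suppose $\xi_*\le\Lambda^{-C_0}$, where $C_0$ is large. By analytic perturbation theory, $K_\theta$ has a simple eigenvalue $\mu(\theta)$ near $1$, and
\[
\mu(\theta)=\bar K_\theta1+\langle\beta_\theta1\rangle+\langle\beta_\theta\sG_\theta\beta_\theta1\rangle+\cdots .
\]
The invariant probability measure of $K$ is $m(F)=\sum_{j\ge0}\langle(\beta\sG)^jF\rangle$. We define
\[
v=\nabla\mu(0)=m(d)=v_1+v_2+\cdots,\qquad M=\nabla^2\mu(0)=DI+M_1+M_2+\cdots .
\]
Here the index is the degree in $\beta$, so that $v_j=\langle(\beta\sG)^{j-1}d\rangle$ and $M_1=\langle a\rangle$. The terms of degree at least $j$ sum to $O(\Lambda^{Cj}\xi_*^j)$. Finally, let
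\[
\varrho=\frac{|v|^3}{M(v^\perp,v^\perp)},
\]
with $\varrho=0$ if $v=0$. This is the radius of curvature at $0$ of the curve $\{\mu=1\}$. The product $\Lambda\varrho$ does not depend on the unit of length.
\end{obs}

\begin{lemma}\label{invariance}
Suppose that the smallness condition of \ref{floquet} holds at levels $n$ and $n+1$ on the same torus, and use the units of level $n$ for both. Then there is an analytic function $\cN(\theta)$ with $\cN(0)>0$ such that
\[
v'=\cN(0)v,\qquad M'=\cN(0)M+v\otimes\nabla\cN(0)+\nabla\cN(0)\otimes v,\qquad m'(\tau')=\cN(0)m(\tau).
\]
In particular, $\varrho'=\varrho$.
\end{lemma}

\begin{proof}
Let $f_\theta$ be the eigenfunction of $K_\theta$, with $f_0=1$. Let $m'_\theta$ be the left eigenvector of $K'_\theta$, with $m_0'=m'$. Apply the identity $K'-I=\cT(K-I)$ to $e^{\theta\cdot x}f_\theta$, and pair with $m'_\theta$. This gives
\[
\mu'(\theta)-1=(\mu(\theta)-1)\cN(\theta),\qquad\cN(\theta)=m'_\theta(\cT_\theta f_\theta)/m'_\theta(f_\theta).
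\]
Differentiating at $0$ gives the first two identities. The measure $m'\cT$ is $K$-invariant and has mass $\cN(0)$, which gives the third.
\end{proof}

To compute means we use the following formula. For $\omega\in\mathbb C^2$ put
\[
\beta[\omega](x)=\int e^{\omega\cdot(y-x)}\beta(x,\mathrm dy)=\omega\cdot d(x)+O(|\omega|^2\xi(x)).
\]
If $\mathsf H$ is a convolution with finitely many Fourier modes and $F$ is a centered local field, then
\begin{equation}\label{fourier}
\E\langle\beta_\theta\mathsf HF\rangle=\Lambda^{-2}\sum_k\hat{\mathsf H}(k)\int\E\big[\beta[\theta+ik](0)\,F(y)\big]e^{-ik\cdot y}\dd y .
\end{equation}
The integral is an entire function of $(\theta,k)$ and does not depend on $\Lambda$.

\begin{lemma}\label{nolog}
There are numbers $c^{(1)}=O(\delta^2)$ and $c^{(2)}=O(\delta\zeta)$, independent of $\Lambda$, such that
\[
\E\tr M_2=c^{(1)}+O(\delta^2\Lambda^{-1/2}),\qquad\E\langle\beta\sG\tilde\tau\rangle=c^{(2)}+O(\delta\zeta\Lambda^{-1/2}).
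\]
\end{lemma}

\begin{proof}
We have $\tr M_2=\Delta_\theta\langle\beta_\theta\sG_\theta\beta_\theta1\rangle|_{\theta=0}$. Since $\beta1=0$, at most one derivative falls on $\sG_\theta$. By finite range, the means of the high parts depend only on the convolution measures near the origin. They therefore converge at rate $\Lambda^{-10}$.

For the low part use \eqref{fourier} with $F=\beta[\theta]$. The integral equals $\sigma(\theta+ik)\cdot\theta$ plus terms of order at least three. Also $\hat\sG_\theta(k)^{-1}$ equals $\frac D2(|k|^2-2ik\cdot\theta)$ plus terms of order at least four. The only contribution of order $|k|^{-2}$ is thus a multiple of
\[
\Delta_\theta\,\frac{(\theta+ik)\cdot\theta}{|k|^2-2ik\cdot\theta}\Big|_{\theta=0}=\frac4{|k|^2}-\frac{4|k|^2}{|k|^4}=0 .
\]
What remains is a Riemann sum of a compactly supported function that is $O(\delta^2|k|^{-1})$ and has gradient $O(\delta^2|k|^{-2})$. It converges at rate $\Lambda^{-1}\log\Lambda$. For $F=\tilde\tau$ and $\theta=0$ the integral in \eqref{fourier} is $O(\delta\zeta|k|)$, so the same argument applies.
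\end{proof}

The negative sign in the next proposition is the reason why the disorder decays.

\begin{proposition}\label{loop}
Let $\cO\subset\{\xi_*\le\Lambda^{-C_0}\}$ be an event, and put $\mathcal E=\delta^5+\PP(\cO^c)^{1/2}$. Then
\[
g-C_\Lambda(\kappa+\delta^4+\mathcal E)\le\Lambda^2\,\E[\varrho^2;\cO]\le g-\frac{g^2}{4\pi}\log\Lambda+C(\kappa+\delta^4)+C_\Lambda\mathcal E,
\]
where $C$ does not depend on $\Lambda$.
\end{proposition}

\begin{proof}
On $\cO$ we have
\[
D^2\varrho^2=|v|^2-2D^{-1}(M-DI)(v^\perp,v^\perp)+O(|v|^2|M-DI|^2).
\]
We expand to degree four in $\beta$ and remove the restriction to $\cO$, at the cost $C_\Lambda\mathcal E$. Each term is decomposed with the partition $(\psi_z)$. Its mean is then a sum of pairings and of a cumulant supported on clusters. In this proof, \emph{admissible error} means $O((\kappa+\delta^4)\Lambda^{-2})$.

The term of degree two has mean $\E|v_1|^2=2\sigma\Lambda^{-2}$. The terms of degree three are multiples of $v_1\cdot v_2$ and $M_1(v_1^\perp,v_1^\perp)$. The low part of $\sG$ has a kernel with bounded derivatives of positive order, and $\beta1=0$. So each cluster contributes at most $C\kappa\Lambda^{-4}$, and these terms are admissible errors. This already proves the lower bound. For the same reason, the fourth cumulants in $|v_2|^2$ and $v_1\cdot v_3$ are admissible errors. Put
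\[
\Sigma=\Lambda^{-2}\sum_{k\ne0}\vartheta(k)|k|^2\hat\sG(k)^2=\frac2{\pi D^2}\log\Lambda+O(1).
\]

\noindent$\bullet$ \emph{The term $2v_1\cdot v_3$, where $v_3=\langle\beta\sG\beta\sG d\rangle$.}
Pairing $v_{1,j}$ with a factor $\beta$ replaces that factor by $\Lambda^{-2}\mathsf M_j$, where $\mathsf M_j=\int\E[d_j(y)\beta]\dd y$. This is a convolution of range one and norm $O(\delta^2)$, with symbol $i\sigma k_j+O(\delta^2|k|^2)$. The pairing with the first factor vanishes, since $\langle\mathsf M_j\,\cdot\rangle=0$. The pairing with the last factor vanishes, since $\sG1=0$. The middle one gives $\Lambda^{-2}\sum_j\E\langle\beta\sG\mathsf M_j\sG d_j\rangle$.

The high part of this is an admissible error. For the low part we use \eqref{fourier}, in which the integral is $i\sigma k_j+O(\delta^2|k|^2)$. Since $\Lambda^{-2}\sum_{0<|k|\le2}|k|^{-1}\le C$, we obtain, up to an admissible error,
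\[
2\,\E[v_1\cdot v_3]=-2\sigma^2\Sigma\Lambda^{-2}.
\]

\noindent$\bullet$ \emph{The term $|v_2|^2$.}
Write $v_2=v_2^{\rm main}+v_2^{\rm rest}$, where $v_2^{\rm main}=\langle d\cdot\nabla S_1\sG d\rangle$. Both parts are centered, by the symmetry in (A4).

The part $v_2^{\rm rest}$ has the form $\Lambda^{-2}\sum_{z,z'}\mathsf m_{z,z'}(\beta,\beta)$, with bilinear forms bounded by $w(z-z')\|\beta\|_z\|\beta\|_{z'}$. Here $w$ is controlled by the high part of $\sG$ and by local suprema of the kernel of $\nabla^2S_1\sG$. The Plancherel and Sobolev inequalities give $\sum w^2\le C$. Hence $\E|v_2^{\rm rest}|^2\le C\delta^4\Lambda^{-2}$.

In Fourier variables,
\[
v_2^{\rm main}=\sum_k\vartheta(k)\hat\sG(k)\big(ik\cdot\overline{\hat d(k)}\big)\hat d(k),\qquad\Lambda^2\,\E\big[\hat d(k)\otimes\overline{\hat d(k)}\big]=\sigma I+O(\delta^2|k|).
\]
The two nonzero pairings in $\E|v_2^{\rm main}|^2$ give $2\sigma^2\Sigma\Lambda^{-2}$ and $-\sigma^2\Sigma\Lambda^{-2}$, up to admissible errors. Since $|v_2|^2\le\frac32|v_2^{\rm main}|^2+3|v_2^{\rm rest}|^2$, we get, up to an admissible error,
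\[
\E|v_2|^2\le\tfrac32\sigma^2\Sigma\Lambda^{-2}.
\]

\noindent$\bullet$ \emph{The terms containing $M$.}
By \eqref{cum}, $\|v_1\|_4+\|M_1\|_4\le C\delta/\Lambda$, and we have just seen that $\|v_2\|_2\le C\delta^2\Lambda^{-1}\sqrt{\log\Lambda}$. So $|v_1|^2|M_1|^2$ and $M_1(v_1^\perp,v_2^\perp)$ give admissible errors.

It remains to treat $\E M_2(v_1^\perp,v_1^\perp)$. Pairing the two factors $v_1$ gives $\sigma\Lambda^{-2}\E\tr M_2$, an admissible error by Lemma~\ref{nolog}. The other pairings turn $\beta_\theta1$ into a constant, which $\sG_\theta$ annihilates. The fourth cumulant is $O(\delta^4\Lambda^{-3})$, because the low parts of $\sG$ and $\nabla_\theta\sG_\theta$ have kernels bounded by $C\Lambda$.

Altogether the main terms are at most $\Lambda^{-2}(2\sigma-\frac12\sigma^2\Sigma)$. Dividing by $D^2$ gives the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{decay}]
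Let $e_n=\kappa_n+B_1\delta_n^4$, with $B_1\ge1$ large. Proposition~\ref{step} gives
\begin{equation}\label{erec}
\delta_{n+1}\le C\delta_n,\qquad e_{n+1}\le\tfrac12e_n+Cg_n^2 .
\end{equation}
Fix an integer $k$, and suppose that $\delta_n$ is small depending on $k$. Then the levels $n,\dots,n+k$ are admissible.

For $j\le k$ consider the torus of side $100L_{n+j}$. Let $\cO$ be the event that the smallness condition of \ref{floquet} holds at all levels $n,\dots,n+j$. Then $\PP(\cO^c)\le C_k\delta_n^{100}$. On $\cO$, the quantity $\Lambda\varrho$ is the same at all these levels, by Lemma~\ref{invariance}. We use the lower bound of Proposition~\ref{loop} at level $n+j$, with $\Lambda=100$, and the upper bound at level $n$, with $\Lambda=100\ell^j$. This gives
\begin{equation}\label{grec}
g_{n+j}\le g_n-cj\,g_n^2+C(e_n+e_{n+j})+C_k\delta_n^5,
\end{equation}
where $c$ and $C$ do not depend on $k$. In particular $g_{n+j}\le g_n+C_k\delta_n^3$. Iterating \eqref{erec} now yields
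\begin{equation}\label{erec2}
e_{n+k}\le2^{-k}e_n+Cg_n^2+C_k\delta_n^5 .
\end{equation}

Put $\Phi_n=g_n+B_2e_n$. We choose first $B_2$ large, then $k$ large, and then $\delta_n$ so small that $C_k\delta_n^5$ is much smaller than $e_n\ge\delta_n^4$. Then \eqref{grec} and \eqref{erec2} give
\[
\Phi_{n+k}\le\Phi_n-g_n^2-e_n\le\Phi_n-c\Phi_n^2 .
\]
Since $\delta_n^4\le\Phi_n$, the smallness of $\delta_n$ propagates. It holds at $n=0$ by Lemma~\ref{initial}, and $\Phi_0\to0$ as $\varepsilon\to0$. So all levels are admissible, and $\sup_n\delta_n\to0$ as $\varepsilon\to0$.

Along the multiples of $k$ we get $g_n\le\Phi_n\le C/n$. Then \eqref{erec2} gives $e_{n+k}\le\frac12e_n+Cn^{-2}$, so $\delta_n^4\le e_n\le Cn^{-2}$. The remaining $n$ are covered by \eqref{erec}.
\end{proof}

\section{Traps and the physical clock}\label{sec:clock}

\textbf{In this section $\varepsilon$ is so small that Theorem~\ref{decay} applies.} We display the dependence on $\ell$ again, up to and including Lemma~\ref{clock}.

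The kernels ignore the time spent in bad regions. To bound this time we measure the cost of steering the diffusion. In the units of level $n$, define $V$, $W$, $Y$ and $\cY$ by
\begin{gather*}
e^{-V(z)}=\inf_{y_0,y_1\in B(z,2)}P_{y_0}\big(X\text{ hits }B(y_1,2)\text{ before leaving }B(z,10)\big),\\
W(z)=\exp\sum_{y\in\Z^2\cap B(z,40)}V(y),\qquad Y(z)=\sup_yE_y[\text{exit time from }B(z,20)],\\
\cY=\|Y(0)W(0)^2\|_{16}.
\end{gather*}

\begin{lemma}\label{steer}
\begin{enumerate}
\item[(a)] Suppose that $|Kf-\tilde Kf|\le R^{-4}\|f\|_\gamma$ on $B(z,10)$ for all $f$, where $\tilde K$ is a radial kernel of range one and variance at least $R^{-2}/2$. Then $V(z)\le3$.
\item[(b)] For every $z$, we have $V'(0)\le\frac C\ell\sum V(y)$, where the sum is over $y\in\Z^2\cap B(0,6\ell)\setminus B(z,40)$.
\item[(c)] For each fixed $A\ge1$ and small $\varepsilon$, we have $\E e^{AV_n(0)}\le2e^{3A}$ for all $n$.
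\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $f=|\cdot-y_1|^{-1}$ is strictly subharmonic, so $Kf\ge f$ where $2\le|\cdot-y_1|\le6$. Let $\pi_0$ be the probability that the chain from $y_0$ enters $B(y_1,2)$ before leaving $B(y_1,6)$. Optional stopping gives $\frac14\le\pi_0+\frac16$, so $\pi_0\ge\frac1{12}>e^{-3}$.

(b) Let $y_0,y_1\in B(0,2\ell)$. Choose the boundary of a square $[-j,j]^2$, with $j$ an integer in $[3\ell,4\ell]$. Choose also a horizontal lattice segment across $[-4\ell,4\ell]^2$ at distance at most $\ell$ from $y_1$. The diffusion from $y_0$ surely hits the boundary of the square. From there we steer it, from one lattice point to the next, along this boundary and then along the segment into $B(y_1,2\ell)$. So the cost is at most the sum of $V$ over the boundary and the segment. At least $\ell/2$ disjoint boundaries and $\ell/2$ disjoint segments avoid $B(z,40)$. We average over them.

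(c) For $n=0$ use (a) and Lemma~\ref{initial}. Suppose the bound holds at level $n$. Split $\Z^2$ into $C$ sublattices on each of which the $V(y)$ are independent. By (b) and H\"older's inequality, $\E e^{2AV'(0)}\le C_{\ell,A}$ if $\ell$ is large. By (a),
\[
\E e^{AV'(0)}\le e^{3A}+C_{\ell,A}\,\PP\Big(\sup_{B(0,10)}\xi'>R^{-4}\Big)^{1/2}\le2e^{3A}.\qedhere
\]
\end{proof}

\begin{lemma}\label{traps}
If $\zeta\le1$, then $\cY'\le\bar H^C\ell^2T+\ell^{3/2}\cY$.
\end{lemma}

\begin{proof}
For $z\in\Z^2\cap B(0,20\ell+1)$, let $\pi(z)$ be the infimum, over starting points on $\partial B(z,20)$, of the probability of leaving $B(0,20\ell)$ before hitting $B(z,1)$. Decomposing the time spent in $B(z,1)$ into excursions gives
\[
Y'(0)\le\sum_zY(z)/\pi(z).
\]
Let $\mathcal B_z$ be the event that $\xi>\ell^{-4}$ somewhere in $B(0,100\ell)\setminus B(z,30)$. Let $\Xi_z=\exp\sum V(y)$, where the sum is over $y\in\Z^2\cap B(0,50\ell)\setminus B(z,40)$. The pair $(\mathcal B_z,\Xi_z)$ is independent of $Y(z)$. We have $\PP(\mathcal B_z)\le C_\ell\delta^{100}$. By Lemma~\ref{steer}(c), with $A$ a large absolute constant, $\E\Xi_z^{192}\le C_\ell$.

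Steering away from $z$ along a lattice ray gives $1/\pi(z)\le W(z)\Xi_z$, and Lemma~\ref{steer}(b) gives $W'(0)\le\Xi_z$. Off $\mathcal B_z$ there are better bounds. We steer only to distance $38$ from $z$, at a cost of at most $W(z)$. From there, by \eqref{barrier}, the chain leaves $B(0,20\ell)$ before entering $B(z,31)$ with probability at least $c/\log\ell$. Moreover $W'(0)\le C$, by Lemma~\ref{defect}(d) and Lemma~\ref{steer}(a) with $\tilde K=K^\circ$. Thus
\[
Y'(0)W'(0)^2\lesssim\sum_zY(z)W(z)+\sum_zY(z)W(z)1_{\mathcal B_z}\Xi_z^3 .
\]
By Cauchy--Schwarz and independence,
\[
\|Y(z)W(z)1_{\mathcal B_z}\Xi_z^3\|_{16}^2\le\|Y(z)W(z)^2\|_{16}\,\|Y(z)\|_{16}\,\|1_{\mathcal B_z}\Xi_z^6\|_{16}\le C_\ell\delta^3\cY^2 .
\]
By \eqref{cum}, the first sum has $L^{16}$ norm at most $C\ell^2\E[Y(0)W(0)]+C\ell\cY$.

If $\xi\le R^{-4}$ on $B(0,60)$, then $W(0)\le C$. In that case the test function $|y|^2$ shows that the chain leaves $B(0,20)$ in at most $CR^2$ steps on average, so that
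\begin{equation}\label{Ygood}
Y(0)\le CR^2\sup_{B(0,20)}\tau .
\end{equation}
Hence $\E[Y(0)W(0)]\lesssim T+C_\ell\delta\cY$. The claim follows, as $\delta$ is small.
\end{proof}

\begin{lemma}\label{clock}
$\zeta_n\le C_\ell\,n^{-1/2}$.
\end{lemma}

\begin{proof}
We show by induction that $\cY_n\le M_0T_n$ and $\zeta_n\le\frac1{10}$, for a constant $M_0$ depending on $\ell$. This holds for $n=0$ by Lemma~\ref{initial} and \ref{facts}. Assume it at level $n$. Then $\cY'\le C_\ell T$ by Lemma~\ref{traps}.

Let $N=\cT^\circ1$, a constant with $\lambda N=1+o(1)$. Let $\cO$ be the event that $\xi\le\delta^{1/2}$ on $B(0,5\ell)$, so that $\PP(\cO^c)\le C_\ell\delta^{50}$. Below, $[F]$ is the $L^8(\PP)$ norm of $\|F(\ell\,\cdot)\|_{\gamma,0}$. We write
\[
\frac{\tau'}{NT}-1=\frac{\cT^\circ\tilde\tau}N+\frac{(\cT-\cT^\circ)\tau}{NT}.
\]
For each center, \eqref{travel} allows us to replace $G^\circ\tilde\tau$ by $\cR(\chi_1\tilde\tau)$. As in \eqref{lowpass}, $\|S_r(\chi_1\tilde\tau)\|_\infty$ has $L^8$ norm at most $C\ell^{1/4}\zeta/r$. So \eqref{schauder} gives $[\cT^\circ\tilde\tau/N]\lesssim\ell^{-3/4}\zeta$.

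On $\cO$ we have $s=s^\circ$, and by the resolvent identity $\cT-\cT^\circ$ has norm at most $C_\ell\sup_{B(0,5\ell)}\xi$ on $C^\gamma$. So this event contributes at most $C_\ell(\delta+\delta^{1/2}\zeta)$ to the second term.

Off $\cO$ we use $(\cT-\cT^\circ)\tau=\operatorname{avg}_o(KG\tau-\bar KG^\circ\tau)$. Here $G\tau\le Y'(0)$ and $G^\circ\tau\le C_\ell\sup_{B(0,5\ell)}\tau$, and this supremum has $L^{16}$ norm at most $C_\ell\cY$ because $\tau\le Y$. Since $H\le\bar H+\xi$, H\"older's inequality bounds the contribution by $C_\ell\PP(\cO^c)^{1/8-1/16-1/100}\le C_\ell\delta^2$.

Altogether $[\tau'/(NT)-1]\le\frac15\zeta+C_\ell\delta$. It follows that $T'\ge\frac34NT\ge\ell^2T/4$ and
\[
\zeta'\le\tfrac12\zeta+C_\ell\delta .
\]
Lemma~\ref{traps} now gives $\cY'/T'\le4\bar H^C+4\ell^{-1/2}M_0\le M_0$, provided $M_0\ge8\bar H^C$. This closes the induction. The rate follows from Theorem~\ref{decay}.
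\end{proof}

From now on $\ell$ is fixed for good, and constants may depend on it.

\begin{proposition}\label{diffusivity}
The effective diffusivities $\nu_n=D_nL_n^2/T_n$ converge to a limit $\nu\in(0,\infty)$.
\end{proposition}

\begin{proof}
Consider the torus of side $\Lambda L_n$, where $\Lambda\ge100\ell$ is a multiple of $\ell$ and is at most a small power of $n$. Let $\cO$ be the event that $\xi_*$ and $\|\tilde\tau\|_\gamma$ are at most $\Lambda^{-C_0}$ at levels $n$ and $n+1$. Then $\PP(\cO^c)\le\Lambda^Cn^{-4}$. On $\cO$ put
\[
\Psi_n=\log\frac{L_n^2\tr M}{2m(\tau)},
\]
computed at level $n$, and define $\Psi_{n+1}$ likewise. Let $\mathcal E=n^{-1}\Lambda^{-1/2}+\Lambda^Cn^{-3/2}$.

Expand $\Psi_n-\log\nu_n$ to degree two in $(\beta,\tilde\tau)$. The linear terms $\tr M_1/(2D)$ and $-\langle\tilde\tau\rangle$ are centered and have variance $O(n^{-1}\Lambda^{-2})$. Apart from their squares, the quadratic terms are $\tr M_2/(2D)-\langle\beta\sG\tilde\tau\rangle$. So by Lemma~\ref{nolog},
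\begin{equation}\label{psi1}
\E[\Psi_n-\log\nu_n;\cO]=c_n+O(\mathcal E),
\end{equation}
where $c_n=O(1/n)$ does not depend on $\Lambda$. The same holds at level $n+1$.

By Lemma~\ref{invariance},
\[
\Psi_{n+1}-\Psi_n=\log\Big(1+\frac{2v\cdot\nabla\cN(0)}{\cN(0)\tr M}\Big).
\]
On $\cO$ we have $\phi\equiv1$, so $\nabla\cN(0)$ is an analytic function of $\beta$. It is invariant under translations of $\beta$, and it vanishes at $\beta=0$ by symmetry. Its linear part therefore depends only on the average of the translates of $\beta$.

For a translation-invariant kernel, $\cN(\theta)=\cT e^{\theta\cdot x}(0)$, which is a local function of $\beta$ that does not involve $\Lambda$. Hence the linear part of $\nabla\cN(0)$ is the spatial average of a centered field of bounded range. Like $v_1$, it has variance $O(n^{-1}\Lambda^{-2})$. So $\E[\Psi_{n+1}-\Psi_n;\cO]=O(\mathcal E)$.

Together with \eqref{psi1} this gives
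\[
(\log\nu_{n+1}+c_{n+1})-(\log\nu_n+c_n)=O(\mathcal E).
\]
If $\Lambda$ is of the order of a sufficiently small positive power of $n$, then $\mathcal E$ is summable in $n$.
\end{proof}

\section{Proof of Theorem~\ref{main} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\cO_n$ be the event that $\xi_n\le n^{-1/4}$ and $|\tilde\tau_n|\le n^{-1/4}$ on $B(0,n^{1/10})$, in the units of level $n$. By Theorem~\ref{decay}, Lemma~\ref{clock} and Markov's inequality, $\PP(\cO_n^c)\le Cn^{1/5-2}$. So almost surely $\cO_n$ holds for all large $n$. Fix such a drift $b$, a starting point $x$ and a time horizon $t_0$.

Given $L$, let $n$ be the largest integer with $L_nn^{1/100}\le L$, and put $\Lambda=L/L_n$. Then $n^{1/100}\le\Lambda\le Cn^{1/100}$. Run the chain of level $n$ for $J=\lceil2t_0\nu\Lambda^2/D_n\rceil$ steps. Its steps have length at most one and $J\le Cn^{1/50}$, so it stays well inside $B(0,n^{1/10})$.

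Its increments have conditional mean $O(n^{-1/4})$ and conditional covariance $D_nI+O(n^{-1/4})$. The accumulated drift is $O(Jn^{-1/4})=o(\Lambda)$. By the martingale functional central limit theorem \cite[Theorem 7.1.4]{EK}, the process $\Lambda^{-1}Z_{\lfloor t\Lambda^2/D_n\rfloor}$, $t\le2t_0\nu$, converges in law to a standard Brownian motion.

The duration of each step has conditional mean $T_n(1+O(n^{-1/4}))$. It is at most the exit time from the ball of radius $20$ around the current position. By the Markov property and \eqref{Ygood}, its conditional second moment is therefore at most $2Y^2\le CT_n^2$. By Doob's inequality, the $j$-th step ends at time $jT_n+o(JT_n)$, in probability and uniformly in $j\le J$.

The physical time $L^2t$ thus corresponds to $(\nu_nt+o(1))\Lambda^2/D_n$ steps, and $\nu_n\to\nu$ by Proposition~\ref{diffusivity}. During each step the diffusion stays within distance $L_n=o(L)$ of the chain. Hence $L^{-1}X_{L^2t}$ converges in law on $[0,t_0]$ to a Brownian motion with covariance $\nu I$.
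\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The first statement is the convergence of the marginal at time one. The second follows from the portmanteau theorem and the Gaussian maximal inequality, applied to each coordinate of the limit.
\end{proof}

\appendix
\section{Appendix}

\begin{lemma}\label{mult}
Suppose that the level is admissible.
\begin{enumerate}
\item[(a)] For $r\ge1$ and $i\le3$, the kernel of $\nabla^i\cR\Delta_r$ is bounded by $R^Cr^{-i}(1+|x|/r)^{-10}$. Its integral is zero if $r<\ell$.
\item[(b)] $\cR\Delta_0$ is convolution with a signed measure of total mass zero, whose variation on $B(x,1)$ is $\lesssim(1+|x|)^{-10}$. The same holds for the multipliers $(1-\vartheta)(1-\hat{\bar K})^{-j}$, $j=1,2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Bessel function $J_0$ satisfies $1-J_0(t)\ge c\min(t^2,1)$. Since $\bar K$ is radial and has range one, it follows that $1-\hat{\bar K}(k)\ge cD\min(|k|^2,1)$. All derivatives of $\hat{\bar K}$ are bounded, and $|\nabla\hat{\bar K}(k)|\le C|k|$. So for $|k|\le2$ the $j$-th derivatives of the symbol of $\cR$ are at most $R^{C_j}(|k|+\ell^{-1})^{-2-j}$. Rescaling and integrating by parts gives (a).

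Testing the bound $\|\bar Kf\|_\gamma\le2\bar H\|f\|_\infty$ with $f=e^{ik\cdot x}$ gives $|\hat{\bar K}(k)|\lesssim|k|^{-\gamma}$. Expand each symbol in (b) in powers of $\hat{\bar K}$ up to order $40$. The polynomial part is the Fourier transform of a compactly supported measure plus a Schwartz function. The remainder and its first ten derivatives are $\lesssim(1+|k|)^{-30\gamma}$, which is integrable. Finally, the symbols vanish at $k=0$.
\end{proof}

\end{document}
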